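# Which reduction types of curves occur in residue characteristic p?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Winters proved in 1974 that every numerically admissible degenerate fibre of weight one occurs in residue characteristic 0. Whether this holds in positive and mixed characteristic has remained open. We show that in genus g ≥ 2 and residue characteristic p > 0 it holds if and only if p > g. For p ≥ g we determine exactly which fibres occur, over every Henselian discrete valuation ring with algebraically closed residue field. This settles genus 2 in all characteristics.

## 1. Introduction

Let O be a Henselian discrete valuation ring with uniformiser π, fraction field K, completion Ô, and algebraically closed residue field k of characteristic p ≥ 0.

A **type** Γ is a finite connected graph, with multiple edges allowed but no loops, whose vertices carry integers m_v ≥ 1 and g_v ≥ 0 such that

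$$b_v=\frac1{m_v}\sum_{\text{edges }vw}m_w\in\mathbb Z .$$

Let r_v be the valence of v. Define an intersection form by C_v² = −b_v and, for v ≠ w, by letting C_v·C_w be the number of edges vw. Put C = ΣC_v and F = Σm_vC_v. Then F·C_v = 0, and the form is negative definite on every proper set of vertices.

The **weight** of Γ is d = gcd(m_v). Its **genus** g is given by

$$2g-2=\sum_v m_v(2g_v-2+r_v).$$

Adjunction applied to F/d shows that d divides g−1.

We say that Γ **occurs over O** if there is a regular proper flat curve over O, with smooth geometrically connected generic fibre, whose special fibre is a strict normal crossings (snc) divisor with dual graph Γ, multiplicities m_v and genera g_v.

A vertex is *contractible* if g_v = 0, b_v = 1, and it is either a leaf or bivalent with distinct neighbours. By Castelnuovo's criterion, contracting it does not affect whether the type occurs. So it suffices to treat **minimal** types, those with no contractible vertex.

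**Problem.** Which types occur over O?

### Previous results

- Winters [Wi] proved that all types of weight one occur when p = 0. His construction also applies in equal characteristic p if p divides no multiplicity.
- Semistable fibres can be realised in mixed characteristic by deforming nodal curves; see Conrad's appendix to [Ba].
- Genus one is treated in [Ta] and [LLR]. In genus 2 there are explicit examples over ℂ [NU], and hyperelliptic equations are available for odd p; see [ACDL].
- Liu, Lorenzini and Raynaud [LLR, Cor. 7.4] proved that if Γ occurs and p ∤ d, then

$$d=1,\quad\text{or some } g_v>0,\quad\text{or } \Gamma\text{ contains a cycle.}\tag{$*$}$$

Dokchitser [Do, §3] poses the problem and notes that it is open in genus greater than one, especially in positive and mixed characteristic. Martínez-Marín [MM, Remark 1.6] records it as still open in November 2026.

### New results

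Let p > 0, let κ be a Kodaira symbol, and let n ≥ 0 and 0 < a < p. Define a type **Γ(κ,n,a)** in four steps.

1. Start with the minimal snc type of an elliptic curve with symbol κ.
2. Attach to the identity component a chain of n vertices of genus 0 and multiplicity 1. Let z be the last vertex, or the identity component if n = 0.
3. Multiply all multiplicities by p.
4. Attach to z two chains of genus 0 vertices, with initial multiplicities a₁ = a and a₁ = p−a. In each chain, set a₀ = p and let a_{i+1} be the least nonnegative residue of −a_{i−1} modulo a_i. Stop at multiplicity 1.

This type has weight one and genus p. Call it **exceptional** if κ is additive and n = 0, or if κ = I_r with r ≥ 1 and n = 1.

**Theorem A.** *Let Γ be a minimal type of genus g ≥ 2.*

1. *If p = 0 or p > g, then Γ occurs over O if and only if it satisfies (∗).*
2. *If p = g, then Γ occurs over O if and only if it satisfies (∗) and is not exceptional.*

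**Theorem B.** *For every prime p and every g ≥ p, there is a type of weight one and genus g that occurs over no O of residue characteristic p.*

Thus **the types of genus g ≥ 2 occurring over O are the same as those occurring over ℂ[[t]] if and only if p = 0 or p > g.** There is no restriction on the ramification of O. In genus 2 and residue characteristic 2, the missing types are exactly Γ(κ,0,1) with κ additive and Γ(I_r,1,1) with r ≥ 1.

We also prove an existence theorem with no condition relating p and g. Let d_v be the gcd of m_v and the multiplicities of its neighbours. Call v **wild** if g_v = 0 and p | d_v. Let W be the set of wild vertices; it is empty if p = 0.

**Theorem C.** *Suppose that d = 1, or some g_v > 0, or p ∤ d and Γ contains a cycle. Suppose also that*

(†) *every nonzero effective divisor A supported on W has a component C_w with A·C_w ≤ 1−r_w.*

*Then Γ occurs over O.*

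In particular, every type with all g_v > 0 occurs over every O. So the graph and multiplicities alone are never obstructed. For 0 < p < g we obtain Theorems B and C, but not a complete list of the types that occur.

### Method

The starting point is the idea of Fantechi and Miró-Roig [FM]. To smooth a possibly non-reduced lci scheme, they use a deformation whose Kodaira–Spencer classes generate the sheaf T¹. The total space is then regular, and generic smoothness finishes the proof.

We apply this idea to the non-reduced curve F. We deform its local equation f to f − π·(unit), and the unit generates T¹. Two changes are needed.

First, their hypothesis H¹(T¹) = 0 fails for our fibres whenever a multiple component has positive genus. We use a logarithmic variant, in the spirit of Kato [Ka], in which obstructions come only from W. Second, generic smoothness is replaced in characteristic p by a perturbation argument.

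We also use classical plumbing, the computation sequences of Artin and Laufer, and the Euler characteristics of principal components from [Do].

## 2. A smoothing criterion

A *formal model of type Γ* is a regular π-adic formal scheme, flat over Ô, whose special fibre is a proper snc divisor of type Γ.

**Lemma 2.1.** *Suppose that Γ has a formal model such that:*

(a) *𝒪(F/d)|_C has order exactly d;*

(b) *at some closed point the completed local ring is Ô[[x,y]]/(ux^m−π), where u is a unit and either p ∤ m or ∂u/∂y is a unit.*

*Then Γ occurs over O.*

*Proof.* An ample line bundle on the special fibre lifts, because H² vanishes on a curve. By Grothendieck's existence theorem, the formal model comes from a regular projective curve X over Ô.

The ring H⁰(X,𝒪) is a discrete valuation ring, totally ramified over Ô of some degree e. Its uniformiser has divisor F/e. Hence e | d and 𝒪(F/d)^{d/e} is trivial, so e = 1 by (a). By (b), Ω_{X/Ô} has generic rank one. The generic fibre is therefore geometrically connected and geometrically reduced. Its geometric singularities are planar, since Ω_{X/Ô} is locally generated by two elements.

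Embed X in projective space so that H¹(𝒪(1)) = 0 on the generic fibre. The Hilbert scheme is smooth at the generic fibre, because its normal bundle is generically a quotient of a sum of copies of 𝒪(1). Moreover, a reduced curve with planar singularities and H¹(𝒪(1)) = 0 is smoothable in projective space [Ha, §29]. So smooth geometrically connected curves are Zariski dense near this point.

Since O is Henselian, the K-points of a smooth K-scheme are π-adically dense in its points over the completion [BLR, §3.6]. They remain dense after removing a nowhere dense closed subscheme. By properness of the Hilbert scheme we obtain a flat projective curve X′ over O, congruent to X modulo π², with smooth geometrically connected generic fibre.

The schemes X′ and X have the same special fibre and the same Zariski tangent spaces at closed points. Thus X′ is regular of type Γ. ∎

A *formal surface of type Γ* is a formal k-scheme Y that is Zariski locally the completion of a smooth surface along an snc divisor. Its reduced curve C is required to be projective, with smooth components having the genera and intersection numbers of Γ.

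Let τ be a generator of 𝒪(−F)|_C. Generically on C_v, write τ = ux^{m_v}, where x is an equation of C_v and u ∈ k(C_v)^×. Call τ **separable along C_v** if p ∤ m_v or du ≠ 0. This does not depend on x.

**Proposition 2.2.** *Let Y be a formal surface of type Γ on which 𝒪(F/d)|_C has order d. Let W be any proper subset of the vertices, let D be a divisor with C ≤ D ≤ F, and let τ generate 𝒪(−F)|_D. Assume that:*

1. *τ is separable along C_v for every v ∉ W;*
2. *H¹(𝒪_A(−D)) = H¹(𝒪_A(−D−F)) = 0 for every effective divisor A supported on W.*

*Then Γ occurs over O.*

*Proof.* Choose one general point on each C_v with v ∉ W. Let S be the set of these points and put V = C∖S.

**Step 1: vanishing on V.** Let M be 𝒪_Y(−D) or 𝒪_Y(−D−F). We claim that H¹(V,M) = 0.

Fix a chain 0 = F₀ < ⋯ < F_l = F whose successive differences are components. By negative definiteness, there is an effective A supported on W with −A·C_w as large as we wish for all w ∈ W.

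The sheaves M(−A−jF−F_i), for j ≥ 0, form a complete filtration of M(−A). Each graded piece is a line bundle on some C_v. If v ∉ W, then C_v∩V is affine. If v ∈ W, the degree of the piece is large and independent of j. So every piece has vanishing H¹ on V.

Successive approximation of Čech cocycles gives H¹(V,M(−A)) = 0. The claim now follows from assumption 2.

In particular, τ extends to a generator t of the ideal 𝒪_Y(−F) over V.

**Step 2: a deformation with regular total space.** Lift (Y,C) to a pair (𝒴,𝒞) over Ô that is locally the completion of a smooth relative surface along a relative snc divisor. Such a lift exists. At each order in π, lifts exist locally and are locally isomorphic by formal smoothness, and the obstruction to gluing lies in H²(C,T_Y(−log C)) = 0.

Let 𝒟 and ℱ be the resulting lifts of D and F. Since H¹(V,𝒪_Y(−D)) = 0, the function t lifts order by order to

$$t_1\in H^0(V,\mathcal O_{\mathcal Y}(-\mathcal D)).$$

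Let f be a local equation of ℱ. Since D ≤ F and 𝒟 is flat over Ô, we can write locally t₁ = ũf + πh, with ũ a unit and h ∈ 𝒪(−𝒟). Then 1−h is a unit, and

$$t_1-\pi=(1-h)(u_1f-\pi),\qquad u_1=\tilde u/(1-h).$$

Here f is a monomial in local coordinates. So t₁ = π defines a regular π-adic formal scheme over V, flat over Ô, with special fibre F|_V. Since h vanishes on C, the generator u₁f restricts to τ on C.

**Step 3: filling in S.** Let s ∈ S lie on C_v, and put m = m_v. Choose a small affine neighbourhood U of s in C_v, containing no node, over which 𝒴 = Spf B[[x]] and 𝒞 = {x = 0}. Write τ = ux^m on U. If p | m, we may assume that du vanishes nowhere on U.

Lift u to u₂ ∈ B, and take the formal scheme u₂x^m = π over U. We glue it to the one from Step 2.

Over U∖{s}, write 𝒴 = Spf B′[[x]] and 𝔞 = (π,x). The two equations are u₁x^m = π and u₂x^m = π, with u₁ ≡ u₂ mod 𝔞. There is an Ô-automorphism of B′[[x]] carrying u₂x^m to u₁x^m:

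- If p ∤ m, fix B′ and multiply x by the m-th root of u₁/u₂ that lies in 1+𝔞.
- If p | m, then u: U∖{s} → 𝔸¹ is étale. For i = 1,2 and every j, the map T ↦ u_i therefore makes B′[[x]]/𝔞^j étale over (Ô[x]/(π,x)^j)[T]. Uniqueness of étale liftings gives an automorphism that fixes x and sends u₂ to u₁.

In both cases the automorphism is the identity modulo 𝔞 and multiplies x by an element of 1+𝔞. Gluing by these automorphisms gives a formal model of type Γ whose line bundles 𝒪(C_v)|_C are those of Y. Thus (a) of Lemma 2.1 holds, and (b) holds at the points of S. ∎

## 3. Proof of Theorem C

From now on W is the set of wild vertices. The first hypothesis of Theorem C ensures that W is a proper subset.

**Choice of components.** For each v choose a smooth projective curve C_v of genus g_v, ordinary if p > 0. Mark distinct points P_e on it, one for each edge e at v.

Choose a line bundle N_v of degree −b_v, and put

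$$M_v=N_v^{m_v/d_v}\Big(\sum_{e=vw}\frac{m_w}{d_v}P_e\Big)\in\operatorname{Pic}^0(C_v).$$

If g_v = 0, then M_v is trivial. If g_v > 0, the group Pic⁰(C_v) is divisible and has elements of every finite order, so we choose N_v such that M_v has order exactly d_v.

Let Y_v be the completion of the total space of N_v along its zero section. A trivialisation of M_v^{d_v} gives a function t_v on Y_v, homogeneous of degree m_v on the fibres, with divisor

$$m_vC_v+\sum_{e=vw}m_w\cdot(\text{fibre over }P_e).$$

**Plumbing.** For an edge e = vw, choose small affine neighbourhoods U_v and U_w of its two marked points, with local equations y and x for these points. Choose fibre coordinates ξ on Y_v and ζ on Y_w. Then

$$t_v=u_v\,\xi^{m_v}y^{m_w},\qquad t_w=u_w\,x^{m_v}\zeta^{m_w},$$

with u_v and u_w units. Rescale ξ and ζ so that these units equal 1 at the marked points.

Remove the marked fibres from all the Y_v. For each edge, glue in the completion of U_v×U_w along xy = 0, using x = ξ and y = ζ. This gives a formal surface Y of type Γ in which C_v has normal bundle N_v. The t_v define a generator τ of 𝒪(−F)|_C.

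We check the hypotheses of Proposition 2.2 with D = C.

**The order of 𝒪(F/d)|_C.** The order divides d. If g_v > 0, the restriction to C_v is M_v^{d_v/d}, which has order d.

Otherwise we may assume that p ∤ d and Γ has a cycle. The monodromy of 𝒪(F/d)|_C around the cycle lies in μ_d(k). At one edge of the cycle, replace ξ by λξ with λ^{m_v} = 1. This preserves the normalisation above and multiplies the monodromy by λ^{±m_v/d}. So we can make the monodromy a primitive d-th root of unity.

**Separability.** Let v ∉ W with p | m_v, and write τ = ux^{m_v} along C_v. We must show that u is not a p-th power.

If some neighbour w has p ∤ m_w, then u has order prime to p at the corresponding node. Otherwise p | d_v, so g_v > 0. A p-th root of u would then trivialise M_v^{d_v/p}, contrary to our choice.

**Vanishing.** Let L be 𝒪 or 𝒪(−F). We prove H¹(L(−C)|_A) = 0 by induction on A. Choose w as in (†). The kernel of

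$$L(-C)|_A\longrightarrow L(-C)|_{A-C_w}$$

is a line bundle on C_w ≅ ℙ¹ of degree −r_w − A·C_w ≥ −1. Its H¹ vanishes, which completes the induction. Proposition 2.2 now applies. ∎

We will verify (†) with a maximum principle.

**Lemma 3.1.** *Suppose that each connected component of W is a tree containing at most one vertex with r_v ≥ 3. Suppose that each such vertex has r_v = 3 and has a neighbour whose multiplicity is divisible by m_v. Then (†) holds.*

*Proof.* Suppose that A = Σa_vC_v violates (†), so A·C_w ≥ 2−r_w on its support. Put φ(v) = a_v/m_v, and let Z ⊂ W be the set where φ is maximal. We have

$$A\cdot C_w=\sum_{\text{edges }ww'}m_{w'}\big(\varphi(w')-\varphi(w)\big).$$

For w ∈ Z every term is at most 0. Hence r_w ≥ 2, and if r_w = 2 then both neighbours lie in Z. Continuing in both directions from such a vertex, we would find in W either a cycle or a path joining two vertices of valence at least 3. Both are excluded.

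So every w ∈ Z is trivalent and has no neighbour in Z. The three terms of the sum are negative, and the term with m_w | m_{w′} is an integer. The sum is an integer, so A·C_w ≤ −2. This contradicts A·C_w ≥ −1. ∎

## 4. Types that do not occur

Let p > 0 and 0 < a < p. We use the following observation.

(4.1) *Let P ≠ Q be points of ℙ¹. If f ∈ k(ℙ¹)^× has divisor congruent to aP+(p−a)Q modulo p, then df/f has no zero.*

Indeed, df/f has exactly two poles, both simple, and its divisor has degree −2.

**Proposition 4.2.** *An exceptional type does not occur over O. This remains true if arbitrary genera are assigned to the vertices of the two chains added in step 4 of its definition.*

*Proof.* Suppose that X is a model. If κ = I₁, first contract the (−1)-curve in the cycle.

Write F = pG+T, where T is supported on the two chains. We have C_z ≅ ℙ¹ and T|_{C_z} = aP+(p−a)Q. The curve C_z meets the rest of G at one point R.

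We will find an effective divisor A ≤ F, supported on the components of G other than C_z, such that:

(i) A∩C_z is the length two subscheme 2R of C_z;

(ii) 𝒪(−G)|_A has a generator σ;

(iii) every function on the k-scheme A restricts to a constant on 2R.

These properties give a contradiction. View π as a section of 𝒪(−G)^{⊗p} with divisor T. Choose a rational section σ′ of 𝒪(−G)|_{C_z} that agrees with σ on 2R. The rational function f = π/σ′^p on C_z satisfies the hypothesis of (4.1). But π/σ^p is a unit on A, so f is a nonzero constant on 2R by (iii). Thus df/f vanishes at R, contradicting (4.1).

**The case κ additive, n = 0.** For κ = II, III, IV, take A = 2C₀+C′+C″. Here C₀ is the central (−1)-curve, and C′, C″ are its neighbours other than C_z. For the starred symbols take A = G−C_z, which is the highest root of a configuration of (−2)-curves of type D or E. Property (i) holds in each case.

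The divisor A can be built from one component by successively adding components that have intersection number 1 with the preceding sum. For II, III, IV, use the order C₀, C′, C″, C₀. For the starred symbols, use a chain of positive roots from a simple root to the highest root.

Let L be a line bundle of degree zero on each component of A. At each step the kernel of restriction of L is 𝒪_{ℙ¹}(−1). Hence H⁰(A,L) restricts isomorphically onto the sections over the first component, which form a copy of k. A nonzero section vanishes nowhere, since A is connected and all degrees are zero. Taking L = 𝒪(−G) and L = 𝒪 gives (ii) and (iii).

**The case κ = I_r, n = 1.** Here G = E+C_z, where E is a cycle of rational curves or a nodal rational curve. Take A = 2E, so that (i) holds.

The bundle 𝒪(G)|_E is killed by p, and Pic⁰(E) = k^× has no p-torsion. So 𝒪(G)|_E is trivial, that is, 𝒪(−E)|_E ≅ 𝒪_E(R). Consider the sequence

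$$0\to\mathcal O_E(R)\to\mathcal O_{2E}\to\mathcal O_E\to0 .$$

Since ω_E is trivial, H¹(𝒪_E(R)) = 0. A generator of 𝒪(−G)|_E therefore lifts to 2E, which gives (ii).

The space H⁰(𝒪_E(R)) is spanned by a section vanishing at R. So H⁰(𝒪_{2E}) is spanned by 1 and a function that is locally divisible by the equations of both E and C_z. This gives (iii). ∎

**Proof of Theorem B.** In Γ(II,0,1), assign genus g−p to the last vertex of one of the two chains. This vertex has multiplicity one, so the resulting type has weight one and genus g. Apply Proposition 4.2. ∎

## 5. The remaining types Γ(κ,n,a)

Let κ ≠ I₀. Choose a minimal Weierstrass equation over k[s] with symbol κ at s = 0; one exists in every characteristic [Ta]. Let Ē be its singular cubic fibre, and let E be the fibre of its minimal snc model ℰ. Let C₀ ⊂ E be the identity component. It is the normalisation of Ē.

Minimal Weierstrass models have rational singularities. Consequently, pulling back line bundles from Ē to E preserves their cohomology.

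**Proposition 5.1.** *If κ is additive, then Γ(κ,1,a) occurs over O.*

*Proof.* Choose distinct points Q, R ∈ C₀ lying on no other component. Blow up ℰ at Q and complete along the strict transform of E, which we still call E. By plumbing as in §3, attach C_z at R, and attach the two chains to C_z. We obtain a formal surface of type Γ(κ,1,a) with

$$\mathcal O(E)|_E=\mathcal O_E(-Q),\qquad \mathcal O(C_z)|_E=\mathcal O_E(R).$$

Since Pic⁰(Ē) = (k,+), the bundle 𝒪_E(R−Q) has order exactly p. In particular 𝒪(F)|_E is trivial.

Let D be the sum of E and all other components, the latter taken with multiplicity one. Then D is obtained from E by attaching a tree of projective lines at one reduced point. So 𝒪(−F)|_D has a generator τ.

The set W consists of the components of E. The generator τ is separable along every other component, because each has multiplicity prime to p or a neighbour with this property.

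For j ≥ 0 we have

$$\mathcal O(-D-jE)|_E\cong\mathcal O(-D-F-jE)|_E\cong\mathcal O_E((j+1)Q-R).$$

On Ē this bundle either has positive degree or is nontrivial of degree zero, so its H¹ vanishes. This proves assumption 2 of Proposition 2.2 for all multiples of E. It then holds for every A supported on W, since H¹ is right exact on curves. The weight is one, so Proposition 2.2 applies. ∎

**Proposition 5.2.** *If κ ≠ I₀ and n ≥ 2, then Γ(κ,n,a) occurs over O.*

*Proof.* We glue a rational piece to an elliptic piece.

**The rational piece.** By Theorem C, the type consisting only of z and its two chains occurs over Ô. Take a point R ∈ C_z that is not a node, and write π = ux^p near R, with u(R) = 1. By (4.1), x and y = u−1 generate the maximal ideal. The completed local ring is therefore

$$\hat O[[x,y]]/(x^p(1+y)-\pi).$$

Blow up n times, following the strict transform of the branch y = x. This attaches to C_z a chain of n curves of multiplicity p. The last curve has a coordinate η, given by y = x+x^nη, and meets its predecessor at η = ∞. Along its affine line, the formal completion has equation

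$$x^p(1+x+x^n\eta)=\pi.\tag{5.3}$$

**The elliptic piece.** Identify C₀ with this η-line so that the zero section passes through ∞. Arrange that C₀ meets the other components of E at 0 if κ is additive, and at 0 and 1 otherwise.

Let Y₁ be the completion of ℰ along E, with the point ∞ removed. Then H¹(Y₁,𝒪) = 0, because Ē∖{∞} is affine and the Weierstrass model has rational singularities.

Define a function h on Y₁ as follows. Put h = 0 unless p = n = 2. If p = n = 2, let λ = 1 for additive κ, and let λ satisfy λ²+λ+1 = 0 otherwise. The polynomial

$$\eta+\lambda\eta+\lambda^2\eta^2$$

equals η² in the first case, and vanishes at both 0 and 1 in the second. So it is a regular function on Ē∖{∞}. Let h be an extension of it to Y₁.

Lift Y₁ over Ô as in Step 2 of Proposition 2.2. Since H¹(Y₁,𝒪) = 0, the functions s and h lift to functions s̃ and h̃. Define the elliptic piece by

$$\tilde s^{\,p}(1+\tilde s+\tilde s^{\,n}\tilde h)=\pi.\tag{5.4}$$

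At every closed point the left side lies in the square of the maximal ideal, while π does not. So this piece is regular. It is flat over Ô, with special fibre pE minus the point ∞.

**Gluing.** Let U ⊂ C₀ be the complement of ∞ and the nodes. Let B be the π-adically complete smooth lift of 𝒪(U), with coordinate η. Over U the lift of Y₁ is Spf B[[x]], with x = s̃.

Let Λ₁ and Λ₂ be the quotients of B[[x]] by (5.4) and (5.3), respectively. Both are x-adically complete, with associated graded ring 𝒪(U)[x]. For c ∈ Λ₂, the substitution x ↦ x(1+xc) defines a B-algebra map Λ₁ → Λ₂ provided that

$$(1+xc)^p\big(1+x+x^2c+x^n(1+xc)^n\,\tilde h(x+x^2c)\big)=1+x+x^n\eta .$$

In Λ₂ we have p ∈ (π) ⊂ (x²). Subtract the right side and divide by x². We obtain a restricted power series equation in c whose reduction modulo x is

$$c+x^{p-2}c^p+x^{n-2}(h-\eta)\equiv0 \pmod x.$$

This reduction has a simple root in 𝒪(U) in every case:

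- if p is odd, it is linear in c;
- if p = 2 and n ≥ 3, take c = 0;
- if p = n = 2, take c = λη.

Hensel's lemma gives a solution c ∈ Λ₂. The resulting map is the identity on associated graded rings, so it is an isomorphism.

Remove the points of 𝔸¹∖U from the formal completion of the rational piece, and glue in the elliptic piece along U. This is a formal model of type Γ(κ,n,a). It has a component of multiplicity one, so Lemma 2.1 applies. ∎

## 6. Proof of Theorem A

Let Γ be minimal of genus g ≥ 2, and assume that p = 0 or p ≥ g. Since d | g−1, we have p ∤ d.

**Necessity.** Proposition 4.2 excludes the exceptional types. Condition (∗) is necessary by [LLR]; here is a short proof. On a model X, the bundle 𝒪(F/d) and the function π define an étale μ_d-torsor, generically given by π^{1/d}. If C is a tree of rational curves, then X is simply connected by proper base change. So π has a d-th root in H⁰(X,𝒪) = O, and d = 1.

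**Sufficiency.** Assume that (∗) holds and that Γ is not exceptional.

Call v *principal* if g_v > 0 or r_v ≥ 3. Principal vertices exist because g ≥ 2. Each half-edge at a principal vertex v begins a path through non-principal vertices. This path either ends at a non-principal leaf (a *tail*) or reaches a principal vertex, possibly v itself (a *link*).

Along a tail or link, the gcd of consecutive multiplicities is constant; call it the *weight* of the path. By minimality, multiplicities strictly decrease along a tail. Its weight μ is therefore a proper divisor of m_v, and it equals the multiplicity of its leaf.

Let l_v be the number of half-edges at v that begin links. As in [Do], but with the opposite sign, put

$$\chi_v=m_v(2g_v-2+l_v)+\sum_{\text{tails at }v}(m_v-\mu).$$

The genus formula becomes Σχ_v = 2g−2, summed over the principal vertices.

If l_v = 0, then v is the only principal vertex and χ_v > 0. If l_v ≥ 1, the bound μ ≤ m_v/2 gives χ_v ≥ 0. Equality holds only when g_v = 0, l_v = 1, and there are exactly two tails, each a single vertex of multiplicity m_v/2. Call such a vertex a *fork*. Its link has weight m_v.

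### Case 1: every wild principal vertex is a fork

Two forks cannot be joined by a link, since that would give g = 1. No cycle passes through a fork. So Lemma 3.1 applies, and Γ occurs by Theorem C. This case includes p = 0.

### Case 2: some wild principal vertex v has χ_v > 0

Every term in χ_v is divisible by p, so χ_v ≥ p.

If a principal vertex w satisfies p | d_w, then all its links and tails have weight divisible by p. Since p ∤ d, following links from v eventually reaches a principal vertex z with p ∤ d_z, along a link of weight divisible by p.

Then p | m_z, so the multiplicities of the neighbours of z sum to 0 modulo p. At least two half-edges at z therefore lead to multiplicities prime to p. Each contributes m_z to χ_z if it begins a link, and at least m_z − m_z/p if it begins a tail. Hence

$$\chi_z\ge-2m_z+m_z+2\Big(m_z-\frac{m_z}{p}\Big)=\frac{m_z}{p}(p-2)\ge p-2 .$$

It follows that 2g−2 ≥ χ_v+χ_z ≥ 2p−2. So Case 2 is impossible when p > g, and **part 1 is proved**.

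Now let p = g. Equality must hold throughout. Thus χ_v = p, the vertex z has genus 0 with one link and two tails, and every other principal vertex is a fork. All principal vertices other than v are linked to v.

We show that either Lemma 3.1 applies, so that Γ occurs by Theorem C, or the following holds:

(E) m_z = p, and all multiplicities outside the two tails of z are divisible by p.

**Suppose that p is odd.** Equality gives m_z = p. Every fork has multiplicity divisible by p, and since p is odd, so do its tails. Thus (E) holds.

**Suppose that p = 2.** Then z is a fork with m_z/2 odd. We have

$$2=m_v(l_v-2)+\sum(m_v-\mu),$$

where m_v and all the μ are even. There are three possibilities.

- *l_v ≥ 3.* Then l_v = 3, m_v = 2, and v has no tails. Every fork has multiplicity 2 and is not wild. If a link returns to v, then (E) holds. Otherwise Lemma 3.1 applies.

- *l_v = 2.* Then m_v = 4, and there is one tail, a single vertex of multiplicity 2. The initial multiplicities of the links are even and sum to 2 modulo 4. So the links have weights 2 and 4, and they end at forks of multiplicities 2 and 4. Thus (E) holds.

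- *l_v = 1.* If m_z = 2, then (E) holds. Otherwise m_z/2 is an odd divisor of m_v/2 greater than 1. The displayed equation has exactly the following solutions for m_v and the tail weights:

  (6; 2,2), (8; 4,2), (12; 6,4), (4; 2,2,2).

  Hence m_z = 6, and m_v is 6 or 12. If m_v = 12, exactly two of the three neighbours of v would have multiplicity divisible by 3. This is impossible, since the three multiplicities sum to 0 modulo 12. So m_v = 6, the vertex v is trivalent, and its link has weight 6. As z is not wild, Lemma 3.1 applies.

**It remains to treat (E).** Delete the two tails of z and divide all multiplicities by p. We obtain a type Γ′ in which all vertices have genus 0 and z is a leaf of multiplicity one. Its genus g′ satisfies

$$2g-2=p(2g'-2)+2p-2,$$

so g′ = 1.

Only z can be contractible in Γ′. A vertex of multiplicity one is contractible only if it is a leaf whose neighbour has multiplicity one. Successive contractions therefore remove a chain of n ≥ 0 vertices of multiplicity one. What remains is a minimal type of genus one with a vertex of multiplicity one.

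By Kodaira's classification, this is the type of a symbol κ ≠ I₀. Its vertices of multiplicity one are permuted transitively by its automorphisms, so we may take the chain to be attached at the identity component.

The two tails of z have initial multiplicities less than p whose sum is divisible by p. These are a and p−a for some a, and they determine the tails. Hence Γ = Γ(κ,n,a).

If κ = I_r, then n ≥ 1 because z is a leaf of Γ′. Since Γ is not exceptional, either κ is additive and n = 1, or n ≥ 2. Propositions 5.1 and 5.2 show that Γ occurs over O. This proves part 2. ∎
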